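\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Dimension of the Fu\v{c}\'ik spectrum and the open set problem for semilinear elliptic equations with jumping nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the Fu\v{c}\'ik spectrum of the Dirichlet Laplacian, that is, with the set of pairs $(a,b)$ for which $-\Delta u=au^+-bu^-$ has a nontrivial solution. Dancer's open set problem asks whether this set can have interior points. We show that it cannot, for every bounded domain of class $C^\infty$ in every dimension. The kink of the nonlinearity prevents the use of Sard's theorem. We therefore introduce a class of functions that are approximated very efficiently by piecewise polynomials. Following crossing points along lines, we prove that this class is stable under integration. A structural condition, which all eigenfunctions satisfy, then places the reduced functional in the class. As a result, every bounded part of the spectrum has upper Minkowski dimension at most one, and it meets each line of positive slope in a set of dimension zero.
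\end{abstract}

\section{Introduction}

We study the non-smooth semilinear elliptic eigenvalue problem
\begin{equation}\label{eq:P}\tag{$P_{a,b}$}
\left\{
\begin{aligned}
-\Delta u&=au^+-bu^- &&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain and $u^\pm=\max\{\pm u,0\}$. Its \emph{Fu\v{c}\'ik spectrum} is
\[
\Sigma:=\{(a,b)\in\R^2\mid \eqref{eq:P}\text{ has a solution }u\in H^1_0(\Omega)\setminus\{0\}\}.
\]
This set was introduced by Fu\v{c}\'ik \cite{Fucik} and Dancer \cite{Dancer77}. It is the resonance set for equations whose nonlinearity has slope $a$ at $+\infty$ and slope $b$ at $-\infty$. If $\lambda_1<\lambda_2\le\dots$ are the Dirichlet eigenvalues, then $\Sigma$ contains the points $(\lambda_i,\lambda_i)$ and the lines $\{a=\lambda_1\}$ and $\{b=\lambda_1\}$.

The simplest example is an interval, for which $\Sigma$ is an explicit countable union of curves. For $N\ge2$, the question whether $\Sigma$ can contain a nonempty open set is known as the \emph{open set problem} \cite{Dancer93}.

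The difficulty lies in the kink. Along a line of positive slope, the points of $\Sigma$ are critical values of a function of finitely many variables. The number of variables can be arbitrarily large, and Sard's theorem requires correspondingly many derivatives \cite{Whitney}. The functional $u\mapsto\int(u^+)^2$ does not have them.

We next recall what is known. The spectrum is a curve or a pair of curves near a simple eigenvalue \cite{GallouetKavian}, and there is always a first nontrivial curve \cite{FigueiredoGossez}. Near an arbitrary eigenvalue, Schechter \cite{Schechter} enclosed $\Sigma$ between two decreasing curves, leaving the region between them undecided. Curves emanating from multiple eigenvalues were studied under nondegeneracy conditions in \cite{BFS}, and further curves were constructed in \cite{MollePassaseo}. The results closest to ours concern generic domains: Dancer \cite{Dancer93} excluded open sets for such domains; see also Pistoia \cite{Pistoia}. These results give no information on a prescribed domain. To our knowledge, the problem has remained open for general smooth domains in every dimension $N\ge2$.

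Our goal is to solve it for all domains of class $C^\infty$. Theorem~\ref{thm:main} below shows that, for every $\kappa>0$, each bounded part of $\Sigma$ can be covered by
\[
O(\delta^{-1-\kappa})\quad\text{squares of side }\delta .
\]
Hence $\Sigma$ is a nowhere dense null set of Hausdorff dimension one. Nothing is assumed about multiplicities or nodal sets.

The starting point is the second-order analysis of non-smooth control problems by Nhu and Sang \cite{NhuSang}, which builds on \cite{ChristofMeyer,ChristofWachsmuth}. It rests on two observations. First, the error made by linearizing a kink is supported where the state crosses the kink, and a structural assumption makes this set thin. Second, the integral of the error can be computed line by line from the crossing points. When $\nabla u\neq0$ on $\{u=0\}$, this gives the curvature term
\begin{equation}\label{eq:curv}
\lim_{\tau\to0}\frac1{\tau^2}\int p\,\big[(u+\tau w)^+-u^+-\tau\1_{\{u>0\}}w\big]\dd x=\frac12\int_{\{u=0\}}\frac{p\,w^2}{|\nabla u|}\dd\mathcal H^{N-1}.
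\end{equation}
We need such a computation to every order, and we need it for singular nodal sets, where already \eqref{eq:curv} may diverge (take $u=x_1x_2$). We therefore do not differentiate the crossing points. We approximate each of them by one polynomial from a short list, and obtain piecewise polynomials in place of a Taylor expansion. The thinness of the crossing set ensures that a bounded number of such steps reaches any prescribed order of accuracy.

The principle that good semialgebraic approximation can replace smoothness in Sard's theorem is due to Yomdin \cite{Yomdin83,Yomdin05,YomdinComte}, and Proposition~\ref{prop:sard} is a variant of his argument. We also use the projection step of cylindrical algebraic decomposition \cite{Collins}, the classical control of Newton's method by critical points (see \cite{Smale}), and Levi's parametrix method. Our contribution is the stability of the approximation class under integration and under solving the non-smooth equation.

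The paper is arranged as follows. Section~\ref{sec:prelim} contains the assumptions, the structural condition and a finite-dimensional reduction. The approximation class is developed in Section~\ref{sec:tame}. In Section~\ref{sec:pde} it is shown to contain the Green function, the eigenfunctions and the reduced functional. The main theorem is proved in Section~\ref{sec:main}.

\section{Notation, standing assumptions and preliminary estimates}\label{sec:prelim}

\paragraph*{Notation}
The Lebesgue measure of a set $E$ is $|E|$. A \emph{box} is a product of bounded open intervals, and a \emph{cube} is a box with equal sides. We fix a box $Q_\Omega\supset\overline\Omega$ and extend functions on $\Omega$ and on $\Omega\times\Omega$ by zero to $Q_\Omega$ and $Q_\Omega\times Q_\Omega$. For a polynomial $p$, the largest modulus of its coefficients is $\norm{p}$.

A kernel $A(x,y)$ is identified with its integral operator, and a bounded function with its multiplication operator. We put $A^T(x,y):=A(y,x)$ and
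\[
\norm{A}_S:=\max\Big\{\operatorname*{ess\,sup}_x\int_\Omega|A(x,y)|\dd y,\ \operatorname*{ess\,sup}_y\int_\Omega|A(x,y)|\dd x\Big\}.
\]
This norm is submultiplicative. It controls the operator norm on $L^2(\Omega)$ and the $L^1$-norm of the kernel.

\medskip
The following assumptions are in force in all sections.
\begin{enumerate}[label=(\textsc{a}\arabic*)]
\item\label{A1} $\Omega\subset\R^N$, $N\ge2$, is bounded, open and connected, and $\partial\Omega$ is of class $C^\infty$.
\item\label{A2} The numbers $\mu>0$ and $r_0\ge\max\{1,\mu^{-1/2}\}$ are arbitrary but fixed. The plane is parametrized by $a=s+\mu t$, $b=t$.
\end{enumerate}
We choose $\rho\in C^\infty(\R^N)$ with $\Omega=\{\rho>0\}$ and $|\nabla\rho|=1$ on $\partial\Omega$. We write
\[
f_{s,t}(u):=au^+-bu^-,\qquad \mathfrak n(u):=\mu\norm{u^+}_{L^2}^2+\norm{u^-}_{L^2}^2,\qquad \Lambda:=(1+\mu)(r_0+1).
\]
Let $\mathcal S$ be the set of triples $(s,t,u)$ such that $|s|,|t|\le r_0$, $u$ solves \eqref{eq:P} and $\mathfrak n(u)=1$. By elliptic regularity, $\mathcal S$ is compact in $\R^2\times C(\overline\Omega)$. By positive homogeneity, it projects onto the part of $\Sigma$ where $|s|,|t|\le r_0$. In particular, $\Sigma$ is closed.

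We use four known results. In the first three, $Q\subset\R^n$ is a box, the polynomials are real and of degree at most $k$, and $C$ depends only on $Q$ and $k$.
\begin{enumerate}[label=(\textsc{f}\arabic*)]
\item\label{F1} Removing the zero sets of $m\ge1$ nonzero polynomials from $Q$ leaves at most $Cm^n$ connected components \cite{Warren}.
\item\label{F2} If $\norm{P}=1$, then $|\{x\in Q\mid |P(x)|\le\tau\}|\le C\tau^{1/k}$ for all $\tau>0$ \cite{BrudnyiGanzburg}.
\item\label{F3} For every $P$ and $\gamma>0$, the set $P(\{x\in Q\mid|\nabla P(x)|\le\gamma\})$ can be covered by $C$ intervals of length $\gamma$ \cite{Yomdin83,YomdinComte}.
\item\label{F4} Let $A$ be a symmetric, uniformly elliptic, Lipschitz matrix field on a ball $B_{2r}\subset\R^N$. Let $v\ne0$ solve $\dv(A\nabla v)=0$ there, with $\sup_{B_{2r}}|v|\le D\sup_{B_r}|v|$. Then
\[
|\{x\in B_r\mid |v(x)|\le\tau\sup\nolimits_{B_r}|v|\}|\le C\tau^\sigma\quad\text{for all }\tau>0,
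\]
where $C,\sigma>0$ depend only on $N$, $r$, $D$ and the ellipticity and Lipschitz constants \cite{GarofaloLin,LogunovMalinnikova}.
\end{enumerate}

The first lemma is a weaker form of the structural assumption of \cite{NhuSang}, where $\sigma=1$. In our setting it holds automatically.

\begin{lemma}[structural condition]\label{lem:SA}
There are $C>0$ and $\sigma\in(0,1]$ such that
\[
|\{x\in\Omega\mid |u(x)|\le\tau\}|\le C\tau^\sigma\quad\text{for all }(s,t,u)\in\mathcal S\text{ and }\tau>0.
\]
\end{lemma}
\begin{proof}
It suffices to argue near a point of $\overline\Omega$. We have $\Delta u+Wu=0$ with $|W|\le\Lambda$. Near a boundary point we pass to boundary normal coordinates and extend $u$ oddly. In these coordinates the coefficient matrix has no mixed normal--tangential entries, so it is extended evenly and remains Lipschitz. In all cases we obtain an equation $\dv(A\nabla u)+\tilde Wu=0$ on a ball $B_{3r}$, where $A$ is Lipschitz and independent of $u$, and $|\tilde W|\le C$.

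Take $r$ small, independently of $u$. The solution $\psi$ of the same equation with $\psi=1$ on $\partial B_{3r}$ then satisfies $\frac12\le\psi\le2$, and $|\nabla\psi|\le C$ on $B_{2r}$. The quotient $v=u/\psi$ solves $\dv(\psi^2A\nabla v)=0$. By unique continuation, $u$ vanishes on no open set. The compactness of $\mathcal S$ thus gives uniform bounds $\sup_{B_r}|v|\ge c>0$ and $\sup_{B_{2r}}|v|\le C$, and \ref{F4} applies.
\end{proof}

Let $G$ be the Green function of $\Omega$. It is symmetric. Comparison with the fundamental solution and Schauder estimates on $\Omega\cap B(x,|x-y|/2)$ give the non-sharp bounds
\begin{equation}\label{eq:green}
|\partial_x^\alpha G(x,y)|\le C_\alpha|x-y|^{1-N-|\alpha|}\quad\text{for all multi-indices }\alpha .
\end{equation}
Let $\phi_i\in C^\infty(\overline\Omega)$ be orthonormal eigenfunctions for the $\lambda_i$. We fix $d\ge1$ with $\lambda_{d+1}\ge2\Lambda$ and set
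\[
K(x,y):=G(x,y)-\sum_{i=1}^d\lambda_i^{-1}\phi_i(x)\phi_i(y),\qquad \varphi_c:=\sum_{i=1}^dc_i\phi_i\quad(c\in\R^d).
\]
The norm of $K$ on $L^2(\Omega)$ is at most $1/(2\Lambda)$.

\begin{lemma}\label{lem:res}
For $\norm{W}_{L^\infty}\le\Lambda$, the operators $U_W:=(I-KW)^{-1}K$ are uniformly bounded from $L^{2N}(\Omega)$ to $L^\infty(\Omega)$. They have symmetric kernels with $\norm{U_W}_S\le C$, and
\[
U_W=K+KWU_W,\qquad (I-KW)^{-1}=I+U_WW .
\]
\end{lemma}
\begin{proof}
The series $U_W=\sum_{j\ge0}(KW)^jK$ converges on $L^2(\Omega)$ and has self-adjoint terms. This yields the identities and the symmetry. By \eqref{eq:green} and Young's inequality, $K$ maps $L^p$ to $L^q$ whenever $0\le\frac1p-\frac1q\le\frac1{2N}$. Hence $(KW)^N$ maps $L^2$ to $L^\infty$, and the first assertion follows from
\[
U_W=\sum_{j<N}(KW)^jK+(KW)^NU_W .
\]
A bounded operator from $L^{2N}$ to $L^\infty$ has a kernel whose rows are bounded in $L^{2N/(2N-1)}$. Together with the symmetry, this bounds $\norm{U_W}_S$.
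\end{proof}

For $z=(s,t,c)\in Z:=(-r_0-1,r_0+1)^{2+d}$ we have $|a|,|b|\le\Lambda$. The contraction principle in $L^2(\Omega)$ therefore gives a unique solution of
\begin{equation}\label{eq:uz}
u_z=\varphi_c+Kf_{s,t}(u_z).
\end{equation}
If $(s,t,u)\in\mathcal S$, then $u=u_z$ with $c_i=\int_\Omega u\phi_i\dd x$. The points $z$ obtained in this way form a set $Z_0\subset[-r_0,r_0]^{2+d}$. We define the \emph{reduced functional}
\begin{equation}\label{eq:F}
F(z):=t+\sum_{i=1}^d\lambda_ic_i^2-\int_\Omega f_{s,t}(u_z)\,\varphi_c\dd x .
\end{equation}

\begin{proposition}\label{prop:red}
The map $z\mapsto u_z$ is Lipschitz continuous from $Z$ to $L^\infty(\Omega)\cap H^1_0(\Omega)$. Moreover, for all $z'=(s',t',c')\in Z_0$ and $z=(s,t,c)\in Z$,
\begin{equation}\label{eq:flat}
\big|F(z)-t'+(s-s')\norm{u_{z'}^+}_{L^2}^2\big|\le C|z-z'|^2 .
\end{equation}
\end{proposition}
\begin{proof}
Writing $f_{s,t}(u_z)=Wu_z$ with $|W|\le\Lambda$, we get $u_z=(I+U_WW)\varphi_c$, which is bounded in $L^\infty$. For $z,z'\in Z$ write instead $f_{s,t}(u_z)-f_{s,t}(u_{z'})=W(u_z-u_{z'})$. Then
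\[
u_z-u_{z'}=(I+U_WW)\varphi_{c-c'}+U_W\big(f_{s,t}(u_{z'})-f_{s',t'}(u_{z'})\big).
\]
This gives the Lipschitz bound in $L^\infty$. The bound in $H^1_0$ then follows from \eqref{eq:uz}.

Put $\mathcal E_{s,t}(u):=\norm{\nabla u}_{L^2}^2-s\norm{u^+}_{L^2}^2-t\,\mathfrak n(u)=\int_\Omega|\nabla u|^2-f_{s,t}(u)u\dd x$. From \eqref{eq:uz},
\[
\norm{\nabla u_z}_{L^2}^2=\sum_i\lambda_ic_i^2+\int_\Omega f_{s,t}(u_z)(u_z-\varphi_c)\dd x,
\]
and so
\[
F(z)=t+\mathcal E_{s,t}(u_z)=t+\mathcal E_{s',t'}(u_z)-(s-s')\norm{u_z^+}_{L^2}^2-(t-t')\,\mathfrak n(u_z).
\]
For $z'\in Z_0$, the functional $\mathcal E_{s',t'}$ and its derivative vanish at $u_{z'}$, and the derivative is Lipschitz on $H^1_0(\Omega)$. Thus $\mathcal E_{s',t'}(u_z)=O(|z-z'|^2)$. Since $\mathfrak n(u_{z'})=1$, we obtain \eqref{eq:flat}.
\end{proof}

\section{Tame families of functions}\label{sec:tame}

\subsection{Definition and elementary operations}

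A \emph{family} is a collection of objects indexed by a small number $\eps>0$ and possibly by further indices, which we suppress. It need not actually depend on $\eps$. Constants, the symbol $O(\cdot)$ and the words ``for small $\eps$'' are always uniform in all indices. A quantity is \emph{moderate} if it is $O(\eps^{-L})$ for some $L$.

\begin{definition}
Let $Q\subset\R^n$ be a box. A function $g$, defined a.e.\ on $Q$, belongs to $\mathcal P_\eps(\eta,k)$ if there are at most $\eps^{-\eta}$ nonzero polynomials of degree at most $k$ (the \emph{walls}) with the following property. On each connected component of $Q$ minus their zero sets (a \emph{cell}), $g$ equals a polynomial $P$ (a \emph{piece}) with $\deg P\le k$ and $\norm P\le\eps^{-k}$.

A family of functions $f\in L^1(Q)$ is \emph{tame} if for all $M\ge1$ and $\eta\in(0,1)$ there is a $k$ such that, for small $\eps$, each member $f$ has an approximant
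\[
g\in\mathcal P_\eps(\eta,k)\quad\text{with}\quad\norm{f-g}_{L^1(Q)}\le\eps^M .
\]
\end{definition}

By \ref{F1}, such a $g$ has $O(\eps^{-n\eta})$ pieces. Since $M$ and $\eta$ are arbitrary, tameness follows once we find approximants with error $O(\eps^M)$, bounded degrees, moderate coefficients and $O(\eps^{-C\eta})$ walls, where the exponent $C$ depends only on the number of variables. All other constants may depend on $M$ and $\eta$.

Polynomials of bounded degree with moderate coefficients are tame, and so are indicator functions of cubes. Sums, moderate scalar multiples and the addition of dummy variables preserve tameness.

\begin{lemma}\label{lem:ops}
The following assertions hold.
\begin{enumerate}[label=(\roman*)]
\item\label{o:lim} If for every $M$ there is a tame family at $L^1$-distance $O(\eps^M)$ from $f$, then $f$ is tame.
\item\label{o:plus} If $f$ is tame, so is $f^+$. Hence the maximum and the minimum of two tame families are tame.
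\item\label{o:prod} If $f(x,y)$ and $\tilde f(y,w)$ are tame and $\operatorname{ess\,sup}_y\int|\tilde f(y,w)|\dd w$ is moderate, then $f(x,y)\tilde f(y,w)$ is tame. The groups of variables $x$ and $w$ may be absent.
\item\label{o:comp} Let $f$ be tame with values in $J=[\eps^L,\eps^{-L}]$. Let $\vartheta$ be a family of smooth functions on $J$ with $|\vartheta^{(j)}(\tau)|\le C_j\eps^{-L'}\tau^{-j}$ for all $j\ge0$, where $L'$ is independent of $j$. Then $\vartheta\circ f$ is tame.
\item\label{o:glue} Suppose that for every fixed $\theta>0$ the family $f\1_{Q'}$ is tame, where $Q'$ runs through the cubes of side $\eps^\theta$. Then $f$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion \ref{o:lim} is immediate. For \ref{o:plus}, let $g$ approximate $f$ and add its nonzero pieces to its walls. Then $g^+$ is piecewise polynomial with $O(\eps^{-n\eta})$ walls.

For \ref{o:prod}, let the stated supremum be $O(\eps^{-L})$. First choose $g\in\mathcal P_\eps(\eta,k)$ within $\eps^{M+L}$ of $f$. Then choose $\tilde g\in\mathcal P_\eps(\eta,\tilde k)$ within $\eps^{M+k}$ of $\tilde f$. The difference $f\tilde f-g\tilde g=(f-g)\tilde f+g(\tilde f-\tilde g)$ is $O(\eps^M)$ in $L^1$, and the walls of $g$ and $\tilde g$ together serve for $g\tilde g$.

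For \ref{o:comp}, divide $J$ by a geometric progression $(\tau_i)$ of ratio $1+\eps^\eta$. It has $O(\eps^{-2\eta})$ terms. Taylor polynomials of degree $j$ on the subintervals give a function $\tilde\vartheta$ with $|\vartheta-\tilde\vartheta|\le C\eps^{\eta(j+1)-L'}$, and their coefficients are moderate. By the construction in \ref{o:plus}, we may truncate an approximant $g$ of $f$ so that it has values in $J$. The Lipschitz constant of $\vartheta$ is $O(\eps^{-L-L'})$. Hence $\tilde\vartheta\circ g$ approximates $\vartheta\circ f$ to any required order. As additional walls we take the nonzero polynomials $P-\tau_i$, where $P$ is a piece of $g$.

For \ref{o:glue}, take $\theta=\eta$ and cover $Q$, up to a null set, by $O(\eps^{-n\eta})$ disjoint cubes $Q'$. Approximate each $f\1_{Q'}$ within $\eps^{M+n}$ and add the approximants. The degree does not increase, and the sum has $O(\eps^{-(n+1)\eta})$ walls.
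\end{proof}

\begin{lemma}\label{lem:smooth}
Let $D$ be a box, $\Omega$ or $\Omega\times\Omega$, and let $\ell=\eps^\theta$ with $\theta\ge0$ fixed. Let $h\in C^\infty(D)$ be a family with $|\partial^\alpha h|\le C_\alpha\eps^{-L}\ell^{-|\alpha|}$ for all $\alpha$. If $Q'$ runs through cubes of side $O(\ell)$, then $h\1_{D\cap Q'}$ is tame. In particular, $h\1_D$ is tame for every fixed $h\in C^\infty(\overline D)$.
\end{lemma}
\begin{proof}
Suppose first that $\1_D$ is tame, as it is for a box. Cut $Q'$ by $O(\eps^{-\eta})$ hyperplanes into cubes of side at most $\ell\eps^\eta$. On each of them that meets $D$, take the Taylor polynomial of $h$ of degree $j$ at a point of the intersection. Elsewhere take zero. Any two points of $D$ are joined in $D$ by a path whose length is at most a constant times their distance. So the resulting function $g$ satisfies $|h-g|\le C\eps^{\eta(j+1)-L}$ on $D\cap Q'$. We choose $j$ large. As $g$ is moderate, it remains to multiply it by a sufficiently accurate approximant of $\1_D$.

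It follows that $\rho$ is tame on $Q_\Omega$. The tame family $\min\{1,\eps^{-M}\rho^+\}$ has $L^1$-distance $O(\eps^M)$ from $\1_\Omega$. Thus $\1_\Omega$ and $\1_{\Omega\times\Omega}$ are tame, and the first step applies to them.
\end{proof}

\subsection{Crossing points and stability under integration}

A root of a polynomial depends on the coefficients in a singular way. Nevertheless, one of a few polynomial formulas always computes it to high accuracy. We identify a polynomial $p$ of degree at most $k$ in one variable with its coefficient vector in $\mathbb C^{k+1}$.

\begin{lemma}\label{lem:roots}
Let $k\ge0$, $B,L\ge1$ and $\eta\in(0,1)$. For small $\eps$ there is a list $\mathcal L$ of at most $\eps^{-\eta}$ complex polynomials on $\mathbb C^{k+1}$, with bounded degrees and moderate coefficients, that has the following property. If
\[
\deg p\le k,\qquad \eps^L\le\norm p\le\eps^{-L},\qquad p(y)=0,\qquad |y|\le B,
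\]
then $|y-\Phi(p)|\le\eps^L$ for some $\Phi\in\mathcal L$.
\end{lemma}
\begin{proof}
We use induction on $k$. For $k=0$ there is nothing to prove. Let $\mathcal L'$ be the list for the data $(k-1,B+1,L+2,\eta/2)$, with the zero polynomial added. Put
\[
\tau:=\eps^{\eta/10},\qquad L':=(k+1)(L+2).
\]
Choose a set $\mathcal N$ of $O(\tau^{-2}|\log\eps|)$ moderate complex numbers, containing $0$, such that every $w$ with $\eps^{L'}\le|w|\le\eps^{-L'}$ is within $\tau|w|$ of $\mathcal N$. For $\Phi'\in\mathcal L'$ and $\nu,\beta\in\mathcal N$ define
\[
y_0:=\Phi'(p')+\nu,\qquad y_{j+1}:=y_j-\beta\,p(y_j).
\]
Let $\mathcal L$ consist of the maps $p\mapsto y_J$, where $J:=\lceil20L/\eta\rceil$. These are polynomials with bounded degrees and moderate coefficients. Their number is $O(\eps^{-9\eta/10}|\log\eps|^2)$, which is at most $\eps^{-\eta}$ for small $\eps$.

Let $p$ and $y$ be as in the statement. The equation $p(y)=0$ bounds the constant term of $p$ by the other coefficients, so $c\norm p\le\norm{p'}\le k\norm p$. Let $\ell$ be the minimum of $1$ and the distance from $y$ to the complex zeros of $p'$. If $\ell<1$, let $y'$ be a nearest zero. If $\ell=1$, let $y'=0$. In both cases $|y-y'|\le B\ell$, and some $\Phi'\in\mathcal L'$ satisfies $|y'-\Phi'(p')|\le\eps^{L+2}$. If $\ell\le\eps^{L+1}$, the choice $\nu=\beta=0$ finishes the proof.

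Now let $\ell>\eps^{L+1}$. There is a $\nu\in\mathcal N$ with $|\nu-(y-y')|\le B\tau\ell$; when $|y-y'|<\eps^{L'}$ we take $\nu=0$. Then
\[
|y_0-y|\le(B+1)\tau\ell .
\]
Factorizing $p'$ gives
\begin{equation}\label{eq:factor}
\Big|\frac{p'(w)}{p'(y)}-1\Big|\le\Big(1+\frac{|w-y|}{\ell}\Big)^{k-1}-1\quad\text{for all }w\in\mathbb C .
\end{equation}
In particular $\norm{p'}\le C\ell^{1-k}|p'(y)|$, and therefore $\eps^{L'}\le|p'(y)|\le\eps^{-L'}$. We may thus choose $\beta\in\mathcal N$ with $|\beta p'(y)-1|\le\tau$. By \eqref{eq:factor},
\[
|1-\beta p'(w)|\le C\tau\le\tau^{1/2}\quad\text{on the disc }|w-y|\le(B+1)\tau\ell .
\]
The map $w\mapsto w-\beta p(w)$ fixes $y$ and contracts this disc by the factor $\tau^{1/2}$. Hence $|y_J-y|\le\tau^{J/2}\le\eps^L$.
\end{proof}

The next result is our substitute for \eqref{eq:curv}.

\begin{theorem}[integration]\label{thm:int}
Let $Q$ and $I$ be boxes. If $f(x,y)$ is tame on $Q\times I$, then $x\mapsto\int_If(x,y)\dd y$ is tame on $Q$.
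\end{theorem}
\begin{proof}
By Fubini's theorem we may assume that $I=(y_-,y_+)$ is an interval. Let $g\in\mathcal P_\eps(\eta,k)$ be within $\eps^M$ of $f$. It suffices to approximate $\int_Ig\dd y$.

\emph{Step 1: the crossing points.} We replace the walls of $g$ by their real irreducible factors and add $y-y_\pm$. We keep one polynomial from each class of proportional ones, normalized by $\norm p=1$. This leaves $m=O(\eps^{-\eta})$ walls.

Let $\mathcal W$ consist of the walls that do not depend on $y$, together with the leading coefficients, discriminants and pairwise resultants, with respect to $y$, of the other walls. The latter walls are irreducible and pairwise coprime over the field $\R(x)$. So $\mathcal W$ consists of $O(m^2)$ nonzero polynomials in $x$ of bounded degree.

Over a cell of $\mathcal W$, the walls have constant degree in $y$, and all their complex roots are simple and distinct. The roots in $\overline I$ are therefore continuous functions
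\[
y_-=y_0(x)<y_1(x)<\dots<y_l(x)=y_+,\qquad l\le km,
\]
and each of them is a root of one fixed wall. The band between two consecutive graphs is connected and meets no wall, so $g$ equals a single piece $P_i$ on it. If $\hat P_i(x,y):=\int_0^yP_i(x,w)\dd w$, then on this cell
\begin{equation}\label{eq:slice}
\int_Ig(x,y)\dd y=\sum_{i=1}^l\big[\hat P_i(x,y_i(x))-\hat P_i(x,y_{i-1}(x))\big].
\end{equation}

\emph{Step 2: additional walls.} Let $L:=k(M+k+1)$. Take the list $\mathcal L$ of Lemma~\ref{lem:roots} for $k$, $L$, $\eta$ and a number $B\ge1$ with $\overline I\subset[-B,B]$. For a wall $p$ that depends on $y$, write $p_x:=p(x,\cdot)$. One of the coefficients of $p_x$ is a polynomial $\pi_p(x)$ with $\norm{\pi_p}=1$. For all such $p$ and all $\Phi\in\mathcal L$, we add to $\mathcal W$ the polynomials
\begin{equation}\label{eq:newwalls}
\pi_p(x)\pm\eps^L\qquad\text{and}\qquad p\big(x,\re\Phi(p_x)\pm\tau\big).
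\end{equation}
Here $\tau\in(\eps^L,2\eps^L)$ is chosen so that none of them vanishes identically, which excludes only finitely many values. The enlarged set has $O(\eps^{-2\eta})$ elements of bounded degree.

\emph{Step 3: the approximant.} Consider a cell of the enlarged set. If $|\pi_p|<\eps^L$ on it for some $p$, we take the piece $0$. By \ref{F2}, these cells have total measure $O(m\eps^{L/k})$. Since $g=O(\eps^{-k})$, they contribute $O(\eps^M)$ to the error.

On any other cell we have $\eps^L\le\norm{p_x}\le C$ for all $p$. Let $y_i$ be a root of the wall $p$, and fix a point of the cell. Lemma~\ref{lem:roots} provides $\Phi_i\in\mathcal L$ such that
\[
|y_i(x)-\re\Phi_i(p_x)|<\tau
\]
at this point. Equality cannot occur anywhere in the cell, because one of the walls \eqref{eq:newwalls} would then vanish. By connectedness, the inequality holds on the whole cell.

We now replace each $y_i(x)$ in \eqref{eq:slice} by $\re\Phi_i(p_x)$. The result is a single polynomial with bounded degree and moderate coefficients. The pointwise error is $O(m\eps^{L-k})=O(\eps^M)$.
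\end{proof}

\subsection{Almost critical values}

\begin{proposition}\label{prop:sard}
Let $f$ be tame on a box $Q\subset\R^n$, let $C_0,M\ge1$, and put $\delta:=\eps^M$. Let $T(f)$ be the set of $t\in\R$ for which there is a cube $Q'\subset Q$ of side $\delta$ with $|f-t|\le C_0\delta^2$ a.e.\ on $Q'$. For small $\eps$, the set $T(f)$ can be covered by $\eps^{-1}$ intervals of length $\delta$.
\end{proposition}
\begin{proof}
Let $\eta:=1/(n+2)$, and choose $g\in\mathcal P_\eps(\eta,k)$ with $\norm{f-g}_{L^1}\le\delta^{n+2}/2$. For $t$ and $Q'$ as in the statement, the set
\[
E:=\{x\in Q'\mid|g(x)-t|\le2C_0\delta^2\}
\]
has measure at least $\delta^n/2$.

Almost every line parallel to a coordinate axis is cut by the walls into $O(\eps^{-\eta})$ intervals. On each of them $g$ is constant or takes every value at most $k$ times. The variation of $g$ on the part of such an interval that lies in $E$ is thus at most $4kC_0\delta^2$. Consequently,
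\[
\int_E|\nabla g|\dd x\le C\eps^{-\eta}\delta^{n+1},
\]
where the gradient is taken inside the cells. Some point of $E$ therefore satisfies $|\nabla g|\le\gamma:=2C\eps^{-\eta}\delta$.

It follows that $t$ is within $2C_0\delta^2$ of $P(\{x\in Q\mid|\nabla P|\le\gamma\})$ for a piece $P$ of $g$. By \ref{F1} and \ref{F3}, $T(f)$ is covered by $O(\eps^{-(n+1)\eta})$ intervals of length $\delta$, and $(n+1)\eta<1$.
\end{proof}

\section{Tameness of the reduced functional}\label{sec:pde}

The operations of Section~\ref{sec:tame} may be applied only a number of times that is independent of $\eps$. A fixed-point iteration is therefore useful only if its contraction factor is a positive power of $\eps$. In the space variables we obtain such a factor by localizing the kernel. In the parameters we obtain it from the structural condition.

\subsection{The Green function and related kernels}

Let $\mathcal T$ be the class of tame families of kernels on $\Omega\times\Omega$ with bounded norm $\norm\cdot_S$. By Lemma~\ref{lem:ops}\ref{o:prod} and Theorem~\ref{thm:int}, this class is stable under sums, transposition, composition and multiplication by bounded tame functions. Moreover, if $A\in\mathcal T$ and $h(y,w)$ is tame, then $\int_\Omega A(x,y)h(y,w)\dd y$ is tame.

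\begin{definition}
A kernel $H$ is \emph{admissible} if it is tame and
\[
|H(x,y)|\le C|x-y|^{1-N},\qquad|\partial_x^\alpha H(x,y)|\le C_\alpha|x-y|^{-N-|\alpha|}\quad\text{for all }\alpha .
\]
\end{definition}

Fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[1,\infty)$. Given $\theta>0$ and $\ell:=\eps^\theta$, we split an admissible kernel as
\[
H=H_0+H_1,\qquad H_0(x,y):=\chi(|x-y|^2/\ell^2)\,H(x,y).
\]
The cutoff factor is tame, by Lemma~\ref{lem:ops}\ref{o:comp} applied to $\max\{|x-y|^2,\eps^L\}$ with $L>2\theta$. Hence $H_0,H_1\in\mathcal T$, and
\begin{equation}\label{eq:split}
H_0=0\ \text{ for }|x-y|\ge\ell,\qquad\norm{H_0}_S\le C\ell,\qquad|\partial_x^\alpha H_1|\le C_\alpha\ell^{-N-|\alpha|}.
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $H$ be admissible, let $A\in\mathcal T$, and let $V$ be a bounded tame family on $\Omega$. If $U$ is a family of symmetric kernels with $\norm U_S\le C$ and $U=A+HVU$, then $U\in\mathcal T$.
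\end{lemma}
\begin{proof}
Fix $\theta>0$ and $J\ge1$, and put $T:=\sum_{j<J}(H_0V)^j$. This operator is the identity plus an element of $\mathcal T$. From $(I-H_0V)U=A+H_1VU$ and the symmetry of $U$, we get
\[
U=T(A+H_1VU)+O(\ell^J),\qquad U=(A^T+UVH_1^T)T^T+O(\ell^J),
\]
with errors measured in $\norm\cdot_S$. Inserting the second identity into the first one gives
\begin{equation}\label{eq:U}
U=TA+TH_1VA^TT^T+TST^T+O(\ell^J),\qquad S:=H_1VUVH_1^T .
\end{equation}
The first two terms belong to $\mathcal T$. By \eqref{eq:split}, the kernel $S$ is smooth in both variables, with $|\partial^\alpha S|\le C_\alpha\ell^{-2N-|\alpha|}$. Also $\norm S_S\le C$.

Let $Q'\subset\R^{2N}$ be a cube of side $\ell$, and let $Q''$ be the concentric cube of side $(2J+1)\ell$. By the support property of $H_0$,
\[
TST^T=T(S\1_{Q''})T^T\quad\text{on }Q'.
\]
Lemma~\ref{lem:smooth} shows that $S\1_{Q''}\in\mathcal T$. By \eqref{eq:U}, the family $U\1_{Q'}$ is thus within $O(\eps^{\theta J})$ of a tame family. Since $J$ is arbitrary, it is tame. Since $\theta$ is arbitrary, Lemma~\ref{lem:ops}\ref{o:glue} completes the proof.
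\end{proof}

\begin{proposition}\label{prop:green}
The kernels $G$ and $K$ are admissible.
\end{proposition}
\begin{proof}
By \eqref{eq:green} and Lemma~\ref{lem:smooth}, we only have to show that $G$ is tame. Write the fundamental solution of $-\Delta$ as $\Gamma(|x|^2)$, so that $\Gamma'(\tau)=-c_N\tau^{-N/2}$. On $\Omega\times\Omega$ define
\[
q:=|x-y|^2+4\rho(x)\rho(y),\qquad A:=\Gamma(|x-y|^2)-\Gamma(q),\qquad E:=\Delta_x[\Gamma(q)].
\]
We have $|x-y|+\rho(x)+\rho(y)\le Cq^{1/2}$, and hence $|\partial^\alpha q|\le C_\alpha q^{1-|\alpha|/2}$. It follows that $|\partial^\alpha E|\le C_\alpha|x-y|^{-N-|\alpha|}$ for derivatives in both variables.

For $E$ itself there is a cancellation. We use
\[
(x-y)\cdot\nabla\rho(x)=\rho(x)-\rho(y)+O(|x-y|^2),\qquad|\nabla\rho(x)|^2=1+O(\rho(x)).
\]
These relations give
\[
|\nabla_xq|^2=|2(x-y)+4\rho(y)\nabla\rho(x)|^2=4q+O(q^{3/2}),
\]
while $\Delta_xq=2N+O(q^{1/2})$. Therefore
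\[
E=\Gamma'(q)\Big(\Delta_xq-\frac N2\,\frac{|\nabla_xq|^2}{q}\Big)=O\big(q^{(1-N)/2}\big)=O\big(|x-y|^{1-N}\big).
\]
Clearly $A=O(|x-y|^{1-N})$ as well.

Both $A$ and $E$ are finite sums of terms $h\,\vartheta(\tilde q)$. Here $h$ is smooth on $\overline\Omega\times\overline\Omega$, $\vartheta$ is a power or the logarithm, and $\tilde q$ is $q$ or $|x-y|^2$. On the set $\{|x-y|>\eps^M\}$ we may replace $\tilde q$ by $\max\{\tilde q,\eps^{2M}\}$. The indicator function of this set needs only one wall. By Lemmas~\ref{lem:ops} and~\ref{lem:smooth}, its products with $A$ and $E$ are tame. The omitted parts are $O(\eps^M)$ in $L^1$. Thus $A\in\mathcal T$, and $E^T$ is admissible.

For $y\in\Omega$, the function $A(\cdot,y)$ vanishes on $\partial\Omega$ and satisfies $-\Delta_xA=\delta_y+E(\cdot,y)$. Hence $A=G+GE$. Transposition gives $G=A-E^TG$, and Lemma~\ref{lem:kernel} applies with $H=-E^T$ and $V=\1_\Omega$.
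\end{proof}

\subsection{Eigenfunctions and dependence on the parameters}

\begin{lemma}\label{lem:eigen}
The functions $u$ with $(s,t,u)\in\mathcal S$ form a tame family.
\end{lemma}
\begin{proof}
Fix $\theta>0$ and split $G=G_0+G_1$ as in \eqref{eq:split}. Then
\[
u=h+G_0f_{s,t}(u),\qquad h:=G_1f_{s,t}(u),\qquad|\partial^\alpha h|\le C_\alpha\ell^{-N-|\alpha|}.
\]
The iterates $v_0:=0$, $v_{j+1}:=h+G_0f_{s,t}(v_j)$ satisfy $\norm{u-v_J}_{L^2}=O(\ell^J)$ for every fixed $J$.

On a cube $Q'$ of side $\ell$, the function $v_J$ does not change if $h$ is replaced by $h\1_{Q''}$, where $Q''$ is the concentric cube of side $(2J+1)\ell$. The family $h\1_{Q''}$ is tame by Lemma~\ref{lem:smooth}, and each step of the iteration preserves tameness. So $v_J\1_{Q'}$ is tame. Assertions \ref{o:lim} and \ref{o:glue} of Lemma~\ref{lem:ops} give the claim.
\end{proof}

For $\bar z=(\bar s,\bar t,\bar c)\in Z_0$, let $Q_{\bar z}$ be the cube of side $4\eps$ centered at $(\bar t,\bar c)$. For small $\eps$ it lies in the box $Q_1:=(-r_0-1,r_0+1)^{1+d}$.

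\begin{theorem}\label{thm:F}
The family of functions
\[
Q_1\ni(t,c)\mapsto F(s,t,c)\,\1_{Q_{\bar z}}(t,c),
\]
indexed by $\eps$, by $\bar z\in Z_0$ and by $s\in[\bar s-2\eps,\bar s+2\eps]$, is tame.
\end{theorem}
\begin{proof}
Let $\bar u:=u_{\bar z}$, let $(\bar a,\bar b)$ correspond to $(\bar s,\bar t)$, and define on $\Omega$
\[
V:=\bar b+(\bar a-\bar b)\min\{1,\bar u^+/\eps\}.
\]
Then $|V|\le\Lambda$, and $V$ is tame by Lemma~\ref{lem:eigen}. Lemma~\ref{lem:res}, Proposition~\ref{prop:green} and Lemma~\ref{lem:kernel} give $U_V\in\mathcal T$. By \eqref{eq:uz}, the function $u_z$ is a fixed point of
\[
\Psi_z(v):=(I+U_VV)\varphi_c+U_V\big(f_{s,t}(v)-Vv\big).
\]
Set $v_0:=\bar u$ and $v_{j+1}:=\Psi_z(v_j)$. For each fixed $j$, the iterate $v_j$ is tame as a function of $(x,t,c)\in Q_\Omega\times Q_1$.

Now let $(t,c)\in Q_{\bar z}$. Proposition~\ref{prop:red} gives $\norm{u_z-\bar u}_{L^\infty}\le C_1\eps$ with a constant $C_1\ge1$. Suppose that $\norm{v-u_z}_{L^\infty}\le C_1\eps$. At points where $|\bar u|>2C_1\eps$, both $v$ and $u_z$ have the sign of $\bar u$, and $V$ equals $\bar a$ or $\bar b$ according to this sign. So the kink can be crossed only in the remaining set, and
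\[
\big|f_{s,t}(v)-f_{s,t}(u_z)-V(v-u_z)\big|\le C\big(\eps+\1_{\{|\bar u|\le2C_1\eps\}}\big)\,|v-u_z| .
\]
We take the $L^{2N}$-norm and use Lemmas~\ref{lem:SA} and~\ref{lem:res}. This yields
\[
\norm{\Psi_z(v)-u_z}_{L^\infty}\le C\eps^{\sigma/(2N)}\norm{v-u_z}_{L^\infty}.
\]
For small $\eps$, all iterates therefore stay within $C_1\eps$ of $u_z$, and $\norm{v_J-u_z}_{L^\infty}=O(\eps^{J\sigma/(2N)})$ for every $J$.

By Lemma~\ref{lem:ops}\ref{o:lim}, the family $u_z(x)\1_{Q_{\bar z}}(t,c)$ is tame in $(x,t,c)$. Formula \eqref{eq:F}, Lemma~\ref{lem:ops} and Theorem~\ref{thm:int} now give the assertion.
\end{proof}

\section{Dimension of the Fu\v{c}\'ik spectrum}\label{sec:main}

Combining Theorem~\ref{thm:F} with Propositions~\ref{prop:red} and~\ref{prop:sard}, we reach our main result.

\begin{theorem}[solution of the open set problem]\label{thm:main}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded domain of class $C^\infty$. Let $B\subset\R^2$ be bounded and let $\kappa>0$. Then the following assertions hold, with constants $C$ independent of $\delta\in(0,1)$.
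\begin{enumerate}[label=(\roman*)]
\item\label{m:plane} The set $\Sigma\cap B$ can be covered by $C\delta^{-1-\kappa}$ squares of side $\delta$.
\item\label{m:line} The intersection of $\Sigma\cap B$ with any given line of positive slope can be covered by $C\delta^{-\kappa}$ segments of length $\delta$.
\end{enumerate}
In particular, $\Sigma$ has Hausdorff dimension one and Lebesgue measure zero, and it is nowhere dense.
\end{theorem}
\begin{proof}
Let $1/\mu$ be the slope of the given line; for \ref{m:plane} take $\mu=1$. In the coordinates of \ref{A2}, the line has the form $s=\mathrm{const}$. Choose $r_0$ so large that $|s|,|t|\le r_0$ on $B$. This determines $d$. Fix $M\ge\max\{1,(d+3)/\kappa\}$ and write $\delta=\eps^M$. It suffices to consider small $\eps$.

Choose $O(\eps^{-2-d})$ points $\bar z\in Z_0$ such that every point of $Z_0$ is within $\eps$ of one of them in the maximum norm. Fix $s\in\R$, and let $z'=(s',t',c')\in Z_0$ satisfy $|s'-s|\le\delta$. Let $\bar z$ be a chosen point within $\eps$ of $z'$. Then $|s-\bar s|\le2\eps$, and the cube $Q'$ of side $\delta$ centered at $(t',c')$ lies in $Q_{\bar z}$. By \eqref{eq:flat},
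\[
|F(s,\cdot)-t''|\le C_0\delta^2\quad\text{on }Q',\qquad\text{where }t'':=t'-(s-s')\norm{u_{z'}^+}_{L^2}^2 .
\]
Thus $t''\in T\big(F(s,\cdot)\1_{Q_{\bar z}}\big)$, and $|t''-t'|\le C\delta$.

We apply Theorem~\ref{thm:F} and Proposition~\ref{prop:sard} for each chosen point $\bar z$ with $|s-\bar s|\le2\eps$. It follows that, uniformly in $s$, the set
\[
\{t'\mid (s',t',c')\in Z_0,\ |s'-s|\le\delta\}
\]
can be covered by $C\eps^{-3-d}\le C\delta^{-\kappa}$ intervals of length $\delta$. This proves \ref{m:line}. Letting $s$ run through $O(\delta^{-1})$ multiples of $\delta$, we obtain \ref{m:plane}.

By \ref{m:plane}, $\Sigma$ is a null set of Hausdorff dimension at most one. The dimension equals one because $\Sigma$ contains the line $\{a=\lambda_1\}$. Being a closed null set, $\Sigma$ is nowhere dense.
\end{proof}

\begin{remark}
The theorem also holds when $\Omega=\prod_i(0,L_i)$ is a box. The smoothness of $\partial\Omega$ entered only through Lemmas~\ref{lem:SA} and~\ref{lem:smooth}, the regularity of the eigenfunctions, the bounds \eqref{eq:green} and Proposition~\ref{prop:green}. For a box, odd reflection across the faces gives the regularity and Lemma~\ref{lem:SA}, and Lemma~\ref{lem:smooth} already covers this case.

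By the method of images, $G$ is the sum of a smooth function on $\overline\Omega\times\overline\Omega$ and of the $3^N$ terms $\pm\Gamma(|x-y^*|^2)$ with $y_i^*\in\{y_i,-y_i,2L_i-y_i\}$. Since $|x-y^*|\ge|x-y|$, the bounds \eqref{eq:green} hold. Each term is tame by the argument used for $A$ in Proposition~\ref{prop:green}.
\end{remark}

\section{Conclusions}

We have shown that the Fu\v{c}\'ik spectrum of the Dirichlet Laplacian has no interior point on any bounded domain of class $C^\infty$, and that it has the smallest possible Hausdorff dimension. In particular, no open region between the curves of \cite{Schechter} is filled by the spectrum, and nonresonance holds for an open dense set of slopes $(a,b)$ of full measure. The proof uses the thinness of the crossing set and the line-by-line evaluation of integrals across the kink, and it needs no regularity of nodal sets. Two questions are not answered here: whether $\Sigma$ is always a countable union of curves, and whether the result persists for boundaries of low regularity.

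\begin{thebibliography}{99}\small

\bibitem{BFS} A.~K. Ben-Naoum, C.~Fabry, D.~Smets, Structure of the Fu\v{c}\'ik spectrum and existence of solutions for equations with asymmetric nonlinearities, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).

\bibitem{BrudnyiGanzburg} Yu.~A. Brudnyi, M.~I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973).

\bibitem{ChristofMeyer} C.~Christof, C.~Meyer, Sensitivity analysis for a class of $H^1_0$-elliptic variational inequalities of the second kind, \emph{Set-Valued Var. Anal.} 27 (2019).

\bibitem{ChristofWachsmuth} C.~Christof, G.~Wachsmuth, No-gap second-order conditions via a directional curvature functional, \emph{SIAM J. Optim.} 28 (2018).

\bibitem{Collins} G.~E. Collins, Quantifier elimination for real closed fields by cylindrical algebraic decomposition, in: \emph{Lecture Notes in Comput. Sci.} 33, Springer, 1975.

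\bibitem{Dancer77} E.~N. Dancer, On the Dirichlet problem for weakly non-linear elliptic partial differential equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 76 (1977).

\bibitem{Dancer93} E.~N. Dancer, Generic domain dependence for non-smooth equations and the open set problem for jumping nonlinearities, \emph{Topol. Methods Nonlinear Anal.} 1 (1993).

\bibitem{FigueiredoGossez} D.~G. de Figueiredo, J.-P. Gossez, On the first curve of the Fu\v{c}\'ik spectrum of an elliptic operator, \emph{Differential Integral Equations} 7 (1994).

\bibitem{Fucik} S.~Fu\v{c}\'ik, Boundary value problems with jumping nonlinearities, \emph{\v{C}asopis P\v{e}st. Mat.} 101 (1976).

\bibitem{GallouetKavian} T.~Gallou\"et, O.~Kavian, R\'esultats d'existence et de non-existence pour certains probl\`emes demi-lin\'eaires \`a l'infini, \emph{Ann. Fac. Sci. Toulouse Math.} 3 (1981).

\bibitem{GarofaloLin} N.~Garofalo, F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, \emph{Indiana Univ. Math. J.} 35 (1986).

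\bibitem{LogunovMalinnikova} A.~Logunov, E.~Malinnikova, Quantitative propagation of smallness for solutions of elliptic equations, in: \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem{MollePassaseo} R.~Molle, D.~Passaseo, Infinitely many new curves of the Fu\v{c}\'ik spectrum, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015).

\bibitem{NhuSang} V.~H. Nhu, P.~Q. Sang, Optimality conditions and Lipschitz stability for non-smooth semilinear elliptic optimal control problems with sparse controls, arXiv preprint, September 2022.

\bibitem{Pistoia} A.~Pistoia, A generic property of the resonance set of an elliptic operator with respect to the domain, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997).

\bibitem{Schechter} M.~Schechter, The Fu\v{c}\'ik spectrum, \emph{Indiana Univ. Math. J.} 43 (1994).

\bibitem{Smale} S.~Smale, The fundamental theorem of algebra and complexity theory, \emph{Bull. Amer. Math. Soc.} 4 (1981).

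\bibitem{Warren} H.~E. Warren, Lower bounds for approximation by nonlinear manifolds, \emph{Trans. Amer. Math. Soc.} 133 (1968).

\bibitem{Whitney} H.~Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935).

\bibitem{Yomdin83} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983).

\bibitem{Yomdin05} Y.~Yomdin, Semialgebraic complexity of functions, \emph{J. Complexity} 21 (2005).

\bibitem{YomdinComte} Y.~Yomdin, G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
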